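\documentclass[reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathsf A}
\newcommand{\B}{\mathsf B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\Large\bfseries Resurgence of the loop expansion of the coloured Jones polynomials for all knots}
\author{Claude}
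\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Melvin--Morton--Rozansky loop expansion of every knot is resurgent. For all but countably many $x$ off the unit circle, and at every root of unity where the expansion is defined, its Borel transform has endless analytic continuation. The singularities lie in finitely many cosets of $4\pi^2\Z+2\pi i\log(x)\Z$, and they move according to the classical limit of the recursion of the coloured Jones polynomials. The same method shows that the Kashaev series of every knot and the Ohtsuki series of every non-zero surgery on a knot are resurgent. The main ingredient is a second recursion, in the level instead of the colour.
\end{abstract}

\tableofcontents

\section{Introduction}
The quantum group $U_q(sl(2))$ gives two families of knot invariants, the coloured Jones and the coloured Alexander polynomials. Anghel \cite{An} obtained both from one graded intersection of Lagrangians, and proposed this as a route to two asymptotic objects which should carry geometric information: the loop expansion and the Gukov--Manolescu series. The loop expansion \cite{MM,BG,Ro} of a knot $K$ with Alexander polynomial $\Delta$ is the series
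\begin{equation}\label{loop}
J_K(x,\hbar)=\sum_{n\ge0}\frac{P_n(x)}{\Delta(x)^{2n+1}}\,\hbar^n,\qquad P_n\in\Q[x^{\pm1}],
\end{equation}
which becomes the normalised $N^{th}$ coloured Jones polynomial at $q=e^\hbar$ when $x=e^{N\hbar}$. In general it diverges. Gukov and Manolescu \cite{GM} conjectured that their series arises from \eqref{loop} by Borel resummation. At $x=1$, \eqref{loop} is the perturbative series of the Kashaev invariant. Garoufalidis \cite{G} conjectured that this series and the Ohtsuki series of a $3$-manifold are resurgent, with singularities at Chern--Simons invariants. Both conjectures require first of all that the Borel transform can be analytically continued.

For the Kashaev and Ohtsuki series, Garoufalidis and L\^e \cite{GL2} proved that the Borel transform converges near the origin. Its continuation is known in cases with closed formulas, such as torus knots and Seifert homology spheres \cite{CG,AM}. For the simplest hyperbolic knots there are precise conjectures supported by computations \cite{GGM,GGMW}, and Fantini and Wheeler \cite{FW} proved the summability of series attached to non-abelian flat connections of $4_1$ and $5_2$. For closures of homogeneous braids, Park resummed \eqref{loop} as a series in $x$ by other means \cite{P2,P3}. To our knowledge, no result on the continuation was available for general knots. Here we prove it, with no hypothesis on the knot.

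\subsection{Main result}
The Borel transform of $\sum a_n\hbar^n$ is $\sum a_n\xi^n/n!$. For a closed discrete set $\Sigma\subset\C$, we call the series \emph{$\Sigma$-resurgent} if its Borel transform converges in a disc around $0$ and continues analytically along every path which starts in this disc and avoids $\Sigma$. We write
\[
x=e^{2\pi i\kappa},\qquad \Lambda_\kappa=4\pi^2(\Z+\kappa\Z).
\]
The group $\Lambda_\kappa$ is discrete exactly when $\kappa\notin\R$ or $\kappa\in\Q$.

\begin{thm}[Resurgence of the loop expansion]\label{main}
Let $K$ be any knot.
\begin{enumerate}
\item There is a discrete set $E\subset\C$ such that, for every $\kappa\notin\R\cup E$, the series $J_K(x,\hbar)$ is $\Sigma$-resurgent for a finite union $\Sigma$ of cosets of $\Lambda_\kappa$.
\item If $\kappa\in\Q$ and $\Delta(x)\neq0$, the same conclusion holds for $J_K(xe^{\mu\hbar},\hbar)$, for every $\mu\in\C$.
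\end{enumerate}
\end{thm}

This is the shape of the ``peacock patterns'' observed in \cite{GGM,GGMW}. Next we describe how the singularities depend on $x$. By \cite{GL1}, the coloured Jones polynomials satisfy a non-trivial recursion
\begin{equation}\label{Ahat}
\sum_j d_j(q^N,q)\,J_{N+j}(K;q)=0,\qquad d_j\in\Z[x^{\pm1},q^{\pm1}].
\end{equation}
We take the $d_j$ coprime, so that $\widehat A(x,L)=\sum_jd_j(x,1)L^j$ is not zero.

\begin{thm}[Motion of the singularities]\label{motion}
Let $\xi(\kappa)$ be holomorphic on an open subset of $\C\setminus(\R\cup E)$, and suppose that a branch of the Borel transform of $J_K(x,\hbar)$ is singular at $\xi(\kappa)$ for all $\kappa$ in this set. Then
\[
\widehat A(x,L)=0\qquad\text{for}\qquad L=\exp\Big(-\frac{d\xi}{d\log x}\Big).
\]
\end{thm}

So each singularity is a primitive of $-\log L\,d\log x$ on the curve $\widehat A=0$. On components shared with the $A$-polynomial, this is the differential of the complex Chern--Simons invariant.

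\subsection{A recursion in the level}
Put $h=\hbar/2\pi i$. We call $s=1/h$ the \emph{level} and $\lambda=\kappa/h$ the \emph{colour}, so that $q=e^{2\pi i/s}$ and $x=q^\lambda$. We write \eqref{loop} as
\[
J(\kappa,h)=\sum_{n\geq0} a_n(\kappa)h^n .
\]
The translations $\A:s\mapsto s+1$ and $\B:\lambda\mapsto\lambda+1$ act on such series by
\[
(\A^c\B^aJ)(\kappa,h)=J\Big(\frac{\kappa+ah}{1+ch},\frac{h}{1+ch}\Big).
\]
Relation \eqref{Ahat} is a recursion in the direction $\B$. We show that there is one in every direction.

\begin{thm}[Recursions in level and colour]\label{rec}
Let $c,a\in\Z$ and let $\Omega\subset\C$ be a closed disc centred at $0$. There are finitely many functions $u_j(\kappa,h)$, holomorphic near $\Omega\times\{0\}$ and not all identically zero on $h=0$, such that
\[
\sum_{j\ge0}u_j(\kappa,h)\,(\A^c\B^a)^jJ=0 .
\]
\end{thm}

The essential point is that the coefficients are convergent in $h$, while $J$ is not.

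\subsection{Role of the quantum dilogarithm}
Replacing $s$ by $s+1$ multiplies each term of the state sum for $J$ by a value of one meromorphic function, built from Faddeev's quantum dilogarithm with parameter close to $1$. We show that this function equals a rational function of the variables $q^{k_i}$, up to terms that telescope.

Theorem \ref{rec} is a formal counterpart of the analytic cocycles which Garoufalidis and Zagier \cite{GZ} and Garoufalidis and Wheeler \cite{GW} found in examples and conjectured in general. Those works suggested both the statement and the use of Faddeev's function. That difference equations produce resurgent series is an idea of \'Ecalle \cite{E}.

\subsection{Kashaev and Ohtsuki series}
The series $J_K(1,\hbar)$ is the expansion at $q=1$ of the element of the Habiro ring which interpolates the Kashaev invariants \cite{HL}. We call it the Kashaev series.

\begin{thm}[Resurgence of the Kashaev and Ohtsuki series]\label{closed}
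Let $K$ be any knot. The Kashaev series of $K$, and the Ohtsuki series of the $p/r$ surgery on $K$ for any $p/r\in\Q\setminus\{0\}$, are $\Sigma$-resurgent for finite unions $\Sigma$ of cosets of $4\pi^2\Z$.
\end{thm}

\subsection{Further directions}
These results give the continuation asserted in \cite{G} and required in \cite{GM}, but not the whole of either conjecture. We prove no bound at infinity in the Borel plane, so we do not obtain Borel summability. We also do not determine the additive constants in the positions of the singularities. The curve $\widehat A=0$ need not be that of the $A$-polynomial, since the AJ conjecture is reported to fail \cite{LLS}. Finally, we do not treat irrational real $\kappa$, or $3$-manifolds which are not surgeries on knots.

\subsection*{Structure of the paper}
Section \ref{S2} places the state sum in a finite-dimensional space of sums, and Section \ref{S3} shows that $\A$ preserves this space. Section \ref{S4} contains the proof of Theorem \ref{rec} and a Gevrey estimate. In Section \ref{S5} we continue the Borel transform for non-real $\kappa$. Section \ref{S6} treats roots of unity and surgeries, and Section \ref{S7} works out the trefoil.

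\section{The state sum and its descendants}\label{S2}
\subsection{State sum}
We write $(w;q)_n=\prod_{j=0}^{n-1}(1-wq^j)$, extended to $n<0$ by the rule $(w;q)_{n+1}=(1-wq^n)(w;q)_n$. In particular $1/(q;q)_n=0$ for $n<0$. The letter $C$ denotes constants which may change from line to line.

We recall the $R$-matrix formula on Verma modules \cite{Ro,HL,P1}. Present $K$ as the closure of a braid with $d$ crossings and cut the first strand open. A state labels the arcs by non-negative integers, with label $0$ at the two open ends. At each crossing one strand, determined by the sign, passes from a label $a$ to $a-k$. The other passes from $a'$ to $a'+k$, where $k\ge0$. A positive crossing has weight
\[
q^{a'(a-k)}\,(q/x)^{a-k}\;\frac{(q;q)_a}{(q;q)_k\,(q;q)_{a-k}}\;\frac{(x^{-1}q;q)_{a'+k}}{(x^{-1}q;q)_{a'}} .
\]
For a negative crossing we invert $q$ and $x$. A closing arc with label $a$ has weight $q^{-a}$, and there is a global integer power of $q/x$.

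Since $K$ is a knot, all labels are integral linear forms in the jumps $k=(k_1,\dots,k_d)$. They are at most $|k|=\sum k_c$. Rewriting the negative crossings in base $q$, the weight of a state is
\begin{equation}\label{F0}
F_0(k)=\chi(k)\prod_{c=1}^d\frac{(q;q)_{a_c}}{(q;q)_{k_c}(q;q)_{a_c-k_c}}\,\frac{(x^{-1}q;q)_{a'_c+k_c}}{(x^{-1}q;q)_{a'_c}},
\qquad
\chi(k)=(-1)^{\sum_iQ_{ii}k_i}\,q^{Q(k)}x^{l(k)} .
\end{equation}
Here $l$ is an integral affine form and $Q$ is a rational quadratic polynomial with integral Hessian $(Q_{ij})$. The sign has this form because signs and odd diagonal entries both come only from the factors $(-1)^{k_c}q^{-k_c(k_c+1)/2}$ at negative crossings.

Each $F_0(k)$ is a Laurent polynomial containing $|k|$ factors of the form $1-x^{-1}q^j$. So $\sum_kF_0(k)$ converges in $\C[[\kappa,h]]$. For $x=q^N$ it is the finite state sum for $J_N(K;q)$. Hence it is the Taylor expansion of $J$.

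\subsection{Descendants}
Fix the disc $\Omega$. Let $\cO$ be the ring of germs of holomorphic functions of $(h,\kappa,\eta)$ along $\{0\}\times\Omega\times\{0\}$, and let $\K$ be its field of fractions. Expanding at the origin and putting $\kappa=\lambda h$, $\eta=\varepsilon h$, we embed $\K$ in
\[
\F=\C(\lambda,\varepsilon)((h)).
\]
The automorphisms $\A:h\mapsto h/(1+h)$ and $\B:\lambda\mapsto\lambda+1$ of $\F$ preserve $\K$. The parameter $\varepsilon$ is a regulator, which will be set to zero at the end.

Let $F$ be obtained from \eqref{F0} by replacing each numerator $(q;q)_{a_c}$ with $(q^{1+\varepsilon};q)_{a_c}$. It is a function $\Z^d\to\F$ which vanishes outside the set of states, and it has the form
\begin{equation}\label{term}
F(k)=\chi(k)\prod_{f=1}^{5d}(q^{1+\nu_f};q)_{\ell_f(k)}^{\sigma_f}.
\end{equation}
The $\ell_f$ are integral affine forms, $\sigma_f=\pm1$ and $\nu_f\in\{0,-\lambda,\varepsilon\}$. The value $\nu_f=0$ occurs only with $\sigma_f=-1$.

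\begin{defn}[Descendants]
For $M\ge0$, let $F^M$ be obtained from \eqref{term} by replacing each $\ell_f$ with $\ell_f-\sigma_fM$. Put $z_i=q^{k_i}$. The \emph{descendants} of $F$ are the functions $z^vF^M$, for $v\in\Z^d$ and $M\geq 0$.
\end{defn}

Each descendant again has the form \eqref{term}. On all of $\Z^d$ we have $F=\Pi_MF^M$, where $\Pi_M$ is the following Laurent polynomial in $z$:
\begin{equation}\label{Pi}
\Pi_M=\prod_{\sigma_f=-1}\ \prod_{j=1}^{M}(1-q^{\nu_f+\ell_f+j})\ \prod_{\sigma_f=1}\ \prod_{j=0}^{M-1}(1-q^{\nu_f+\ell_f-j}).
\end{equation}
Similarly, there is $M_0$ such that, on all of $\Z^d$,
\begin{equation}\label{shift}
F^M(k\pm e_i)=F^{M+M_0}(k)\cdot(\text{a Laurent polynomial in $z$}).
\end{equation}
This polynomial has coefficients in $\cO$, and its degree is bounded independently of $M$.

The value $F^M(k)$ vanishes unless all $k_c\ge-M$. When it is non-zero, its order in $h$ is $|k|-5dM$. So the sum of a descendant over $\Z^d$ converges in $\F$. Let $V\subset\F$ be the $\K$-span of these sums.

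\begin{prop}[Finite dimension]\label{finite}
The space $V$ has finite dimension over $\K$, and $\B V\subset V$.
\end{prop}
\begin{proof}
The function $\B F^M$ is $F^{M+1}$ times a Laurent polynomial in $z$ over $\K$. This gives the second claim.

For the first we follow Bernstein's argument, adapted to $q$-difference modules in \cite{Sa}. Let $\cN$ be the $\K$-span of the descendants and let $T_i$ be the shift $k\mapsto k+e_i$. Let $\cN_j$ consist of the products of $F^{M_0j}$ with Laurent polynomials of degree at most $Cj$. If $C$ is large, these spaces exhaust $\cN$, the operators $z_i^{\pm1}$ and $T_i^{\pm1}$ send $\cN_j$ into $\cN_{j+1}$, and $\dim\cN_j=O(j^d)$.

We claim that $\cN/(T_d-1)\cN$, filtered by the images of the $\cN_j$, has the same properties with $d-1$ in place of $d$. Only the dimension bound needs proof. Let $Z_j$ be the kernel of $T_d-1$ on $\cN_j$. The spaces $z_d^nZ_j\subset\cN_{2j}$, for $|n|\le j$, consist of eigenvectors of $T_d$ with the distinct eigenvalues $q^n$. Hence $\dim Z_j=O(j^{d-1})$. For any $j'\ge j$, the image of $\cN_j$ has dimension at most
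\[
\dim\cN_{j'+1}-\dim\cN_{j'}+\dim Z_{j'} .
\]
For a suitable $j'\in[j,2j]$ this is $O(j^{d-1})$, which proves the claim.

After $d$ such steps we find that $\cN/\sum_i(T_i-1)\cN$ is finite-dimensional. Summation over $\Z^d$ maps it onto $V$.
\end{proof}

\section{Shifting the level}\label{S3}
\begin{prop}[Stability under the level shift]\label{level}
We have $\A V\subset V$.
\end{prop}

In this section $F$ denotes an arbitrary descendant, and $F^M$, $\Pi_M$ are formed from it. We must show that $\A\sum_kF(k)\in V$. The proof has four steps.

\subsection*{Step 1. Analytic amplitudes}
Put $b=\sqrt{1+h}$. We use variables $y\in\C^d$, related to the lattice by $y=hk/b$. Then $z_i=e^{2\pi iby_i}$. So $\Pi_M$ and the rational functions $\rho_i=F(k+e_i)/F(k)$ become functions of $y$.

Let $\cE_L$ be the space of functions $g(y;h,\kappa,\eta)$ which are holomorphic for $|\Re y_i|<L$ and $(h,\kappa,\eta)$ near $\{0\}\times\Omega\times\{0\}$, and which satisfy a bound $|g|\le Ce^{C|y|}$ there. Let $\cM_L=\bigcup_M\Pi_M^{-1}\cE_L$. Define
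\[
\tau_ig(y)=g(y+b^{-1}e_i),\qquad D_ig(y)=\rho_i(y)\,g(y+hb^{-1}e_i).
\]
The functions $z_i$ are invariant under all $\tau_j$, so these $2d$ operators commute. By \eqref{shift}, they map $\cM_L$ into $\cM_{L-2}$. Each operation below decreases $L$ by a bounded amount, and the number of operations depends only on $d$. So we start with $L$ large and omit it from the notation.

For $g\in\Pi_M^{-1}\cE$ we set
\[
\langle g\rangle=\sum_{k\in\Z^d}F^M(k)\,(\Pi_Mg)(hk/b)\in\F,
\]
using the Taylor series of $\Pi_Mg$ at the origin. This does not depend on $M$. It has two properties.
\begin{itemize}
\item[(a)] $\langle D_ig\rangle=\langle g\rangle$. This follows from \eqref{shift} by shifting the summation index.
\item[(b)] If $g$ is invariant under all $\tau_i$, then $\langle g\rangle\in V$. Indeed, $\Pi_Mg$ is then a holomorphic function of $z\in(\C^*)^d$ with polynomial growth. So it is a Laurent polynomial with coefficients in $\cO$.
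\end{itemize}

\subsection*{Step 2. The level shift as an amplitude}
Faddeev's quantum dilogarithm (\cite{Fa}, \cite[Appendix A]{AK}) is
\[
\Phi_b(t)=\exp\int_{\R+i/2}\frac{e^{-2itv}}{4\sinh(bv)\sinh(v/b)}\,\frac{dv}{v},\qquad |\Im t|<\tfrac12\Re(b+b^{-1}).
\]
It extends meromorphically and satisfies
\[
\Phi_b(t-\tfrac i2b^{\pm1})=(1+e^{2\pi b^{\pm1}t})\,\Phi_b(t+\tfrac i2b^{\pm1}),\qquad \Phi_b(t)\Phi_b(-t)=\Phi_b(0)^2e^{\pi it^2}.
\]
Put $\Psi(y)=\Phi_b\big(iy+\frac i2(b-b^{-1})\big)$. Since $b^2=1+h$, the first relation becomes
\begin{equation}\label{Psi}
\Psi(y+b)=\frac{\Psi(y)}{1-qe^{2\pi iby}},\qquad \Psi(y+b^{-1})=\frac{\Psi(y)}{1-e^{2\pi iy/b}} .
\end{equation}
For small $h$, the integral above is bounded when $\Re t\le0$ and $|\Im t|\le0.9$. Together with the inversion relation, this shows that $\Psi^{\pm1}$ is holomorphic and $O(e^{C|y|})$ on $|\Re y|\le3/4$, uniformly in $h$. Iterating the first equation of \eqref{Psi}, we see that on any given vertical strip
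\begin{equation}\label{poles}
\Psi(y)\prod_{j=0}^{M-1}(1-q^{-j}e^{2\pi iby})\qquad\text{and}\qquad\Psi(y)^{-1}\prod_{j=1}^{M}(1-q^{j}e^{2\pi iby})
\end{equation}
are holomorphic and $O(e^{C|y|})$, provided that $M$ is large.

Define
\begin{equation}\label{G}
G(y)=\exp\Big(-2\pi i\,\frac{h^2}{b^2}\big(Q(k)+\lambda\, l(k)\big)\Big)\prod_f\Psi\Big(\frac hb\big(\ell_f(k)+\nu_f\big)\Big)^{\sigma_f},\qquad k=\frac{by}h .
\end{equation}
The negative powers of $h$ cancel, so $G$ is a meromorphic function of $(y,h,\kappa,\eta)$. It is holomorphic near the origin.

\begin{lem}[Properties of $G$]\label{lemG}
We have $G\in\cM$ and $\tau_iD_iG=G$ for all $i$. Moreover $\A\sum_kF(k)\in\K\cdot\langle G\rangle$.
\end{lem}
\begin{proof}
The exponent in \eqref{G} is $-2\pi i$ times a real quadratic form in $y$, plus terms of lower degree. So the exponential is $O(e^{C|y|})$ when $\Re y$ is bounded. Comparing \eqref{poles} with \eqref{Pi} gives $G\in\cM$.

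Since $b^{-1}+hb^{-1}=b$, we have $\tau_iD_iG(y)=\rho_i(y)\,G(y+be_i)$. By the first equation of \eqref{Psi}, the change of each factor $\Psi^{\sigma_f}$ cancels the contribution of the corresponding Pochhammer symbol to $\rho_i$. Write $Q_i=\partial_i(Q+\lambda l)$. The function $\chi$ contributes $(-1)^{Q_{ii}}e^{2\pi ih(Q_i+Q_{ii}/2)}$ to $\rho_i$. Under $k\mapsto k+b^2h^{-1}e_i$, the exponential in \eqref{G} is multiplied by $e^{-2\pi i(hQ_i+b^2Q_{ii}/2)}$. The product of these two factors is $1$. This proves the invariance.

Finally, put $q'=\A q=e^{2\pi ih/b^2}$. Dividing the two equations \eqref{Psi}, and using $b-b^{-1}=h/b$, we get
\[
\frac{\Psi((n+1)h/b)}{\Psi(nh/b)}=\frac{1-q'^{\,n+1}}{1-q^{\,n+1}} .
\]
Hence $\A$ multiplies $(q^{1+\nu};q)_n$ by $\Psi((n+\nu)h/b)/\Psi(\nu h/b)$. Since $\A h-h=-h^2/b^2$, it multiplies $\chi$ by the exponential in \eqref{G}. Thus
\[
\A F(k)=F(k)\,G(hk/b)\prod_f\Psi(\nu_fh/b)^{-\sigma_f}\qquad\text{for all }k\in\Z^d .
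\]
The last product lies in $\K$, and we conclude by summing over $k$.
\end{proof}

\subsection*{Step 3. Solving additive difference equations}
Consider the exterior algebra on symbols $\beta_1,\dots,\beta_d$ with coefficients in $\cM$, and the differential $\delta=\sum_i(\tau_i-1)\beta_i$.

\begin{lem}[Exactness]\label{exact}
A $\delta$-closed form of positive degree is $\delta$-exact.
\end{lem}
\begin{proof}
As $\Pi_M$ is invariant under the $\tau_i$, we may work with coefficients in $\cE$. We first solve $(\tau-1)S g=g$ in one variable $y$, the other variables being parameters. If $g$ decays exponentially as $\Im y\to\pm\infty$, put
\[
Sg(y)=\frac{ib}2\int_{i\R}g(t)\cot\big(\pi b(y-t)\big)\,dt,\qquad 0<\Re y<\Re b^{-1}.
\]
Moving the contour continues this function across both edges of the strip, and the residue gives the required equation. The equation then extends $Sg$ to the larger strip, on which it is bounded.

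In general, let $w(y)=\pi^{-1/2}\int_{-\infty}^{-iy}e^{-t^2}dt$. On vertical strips, $w$ is bounded and has Gaussian decay as $\Im y\to-\infty$, while $1-w$ has Gaussian decay as $\Im y\to+\infty$. For $n$ large, $z^nwg$ and $z^{-n}(1-w)g$ decay exponentially in both directions. So we may take the solution
\[
z^{-n}S(z^nwg)+z^{n}S\big(z^{-n}(1-w)g\big).
\]
Applied in the variable $y_j$, this gives a solution $S_jg\in\cE$ of $(\tau_j-1)S_jg=g$. If $g$ is invariant under some $\tau_i$ with $i\ne j$, then so is $S_jg$.

Now let $\omega$ be closed and involve only $\beta_1,\dots,\beta_j$. Then $\omega$ is invariant under $\tau_i$ for $i>j$. Write $\omega=\beta_j\omega'+\omega''$, where $\omega'$ and $\omega''$ do not involve $\beta_j$. The closed form $\omega-\delta(S_j\omega')$ involves only $\beta_1,\dots,\beta_{j-1}$. The lemma follows by induction on $j$.
\end{proof}

\subsection*{Step 4. A periodic representative}
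Adjoin further exterior generators $\alpha_1,\dots,\alpha_d$ and put $\partial=\sum_i(D_i-1)\alpha_i$. Consider the form of total degree $d$
\[
\omega=(\alpha_1-\tau_1\beta_1)\cdots(\alpha_d-\tau_d\beta_d)\,G .
\]
Lemma \ref{lemG} gives $(\tau_i-1)G=-(D_i-1)\tau_iG$. As all the operators commute,
\[
(\partial+\delta)\,\omega=\sum_i(D_i-1)(\alpha_i-\tau_i\beta_i)\,\omega=0 .
\]
So the component of $\omega$ of highest degree in the $\beta$'s is $\delta$-closed. If this degree is positive, Lemma \ref{exact} allows us to remove that component by subtracting a $(\partial+\delta)$-exact form. After at most $d$ such steps we are left with a closed form $P\alpha_1\cdots\alpha_d$, with $P\in\cM$.

Closedness says that $P$ is invariant under all $\tau_i$. The coefficient of $\alpha_1\cdots\alpha_d$ in $\omega$ was $G$, so $P-G\in\sum_i(D_i-1)\cM$. By (a) and (b),
\[
\langle G\rangle=\langle P\rangle\in V .
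\]
Together with Lemma \ref{lemG}, this proves Proposition \ref{level}.\qed

\section{Recursions and the growth of the coefficients}\label{S4}
\begin{proof}[Proof of Theorem \ref{rec}]
The maps $\A$ and $\B$ are injective and semilinear on the finite-dimensional space $V$, so they are bijective on $V$. Let $J^\varepsilon=\sum_kF(k)$ be the regularised state sum. It belongs to $V\cap\C[\lambda,\varepsilon][[h]]$, and it reduces to $J$ at $\varepsilon=0$. By Propositions \ref{finite} and \ref{level}, there is a non-trivial relation
\[
\sum_ju_j\,(\A^c\B^a)^jJ^\varepsilon=0,\qquad u_j\in\cO .
\]
Divide by the largest power of $\eta=\varepsilon h$ which divides all the $u_j$, and set $\varepsilon=0$. Then divide by the largest common power of $h$. This gives the required relation in $\C[[\kappa,h]]$. The coefficient of each power of $h$ in it is meromorphic on $\Omega$ and has zero Taylor series at $\kappa=0$. So the relation holds on all of $\Omega$.
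\end{proof}

Likewise, \eqref{Ahat} holds for all positive integers $\lambda=N$, and therefore
\begin{equation}\label{Brec}
\sum_jd_j(x,q)\,\B^jJ=0 .
\end{equation}
Near $x=1$, the following estimate is of the kind proved in \cite{GL2}.

\begin{lem}[Gevrey estimate]\label{gevrey}
On each compact set of $\kappa$ where $\Delta(x)\ne0$ we have $|a_n(\kappa)|\le C^{n+1}n!$.
\end{lem}
\begin{proof}
Let $n\geq1$, $|\kappa|\le\delta$ and $|h|\le\delta/(n+|k|)$. In \eqref{F0}, the function $\chi$ and the $q$-binomial coefficients are bounded by $C^{|k|+1}$, with $C$ independent of $\delta\le1$. Each of the $|k|$ remaining factors is at most $C\delta$. So $|F_0(k)|\le C4^{-|k|}$ if $\delta$ is small. By Cauchy's inequality, the coefficient of $h^n$ in $F_0(k)$ is at most
\[
C4^{-|k|}\big((n+|k|)/\delta\big)^n\le C(e/4)^{|k|}(e/\delta)^n\,n! .
\]
Summing over $k$ proves the estimate for $|\kappa|\le\delta$.

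Next we show that the exponents occurring in $P_n$ are $O(n)$. Expand the operator in \eqref{Brec} as $\sum_{m\ge m_0}h^m\mathcal D_m$, with $\mathcal D_{m_0}\ne0$. Each $\mathcal D_m$ is a sum of terms $x^e\,p(x\,d/dx)$, where $p$ is a polynomial and $|e|\le e_0$ for a fixed $e_0$. We have
\[
\mathcal D_{m_0}a_n=-\sum_{m>m_0}\mathcal D_ma_{n+m_0-m}.
\]
Let $v_n$ be the order of $a_n$ at $x=0$. Unless $v_n$ is one of the finitely many roots of the indicial polynomial of $\mathcal D_{m_0}$, this gives $v_n\ge\min_{i<n}v_i-2e_0$. Hence $v_n\ge-C(n+1)$. The same holds at $x=\infty$.

A Laurent polynomial with exponents $O(n)$ is bounded on any compact subset of $\C^*$ by $C^{n+1}$ times its maximum on a fixed disc around $1$. Applying this to $P_n$ proves the lemma.
\end{proof}

\section{Continuation of the Borel transform}\label{S5}
In this section we prove Theorem \ref{main}(1) and Theorem \ref{motion}. We use the variable $\zeta=\xi/2\pi i$, in which the Borel transform is
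\[
\varphi(\kappa,\zeta)=\sum_na_n(\kappa)\frac{\zeta^n}{n!}.
\]
By Lemma \ref{gevrey}, it is holomorphic near $(\kappa_0,0)$ whenever $\Delta(e^{2\pi i\kappa_0})\ne0$. The proof is divided into four steps.

\subsection*{Step 1. Two equations in the Borel plane}
Theorem \ref{rec} with $(c,a)=(1,0)$, and relation \eqref{Brec}, give equations
\[
\sum_ju_j(\kappa,h)\,\A^j(hJ)=0,\qquad\sum_jv_j(\kappa,h)\,\B^j(hJ)=0,
\]
where $v_j=d_j(x,q)$ and we have absorbed the units $1+jh$ into $u_j$. Put
\[
\fp(\kappa,X)=\sum_ju_j(\kappa,0)X^j,\qquad\fq(\kappa,L)=\sum_jv_j(\kappa,0)L^j=\widehat A(x,L).
\]
For each of these polynomials, consider its highest and lowest coefficients among those that are not identically zero. Let $E_\Omega\subset\Omega$ be the finite set of zeros of these four coefficients and of $\Delta(e^{2\pi i\kappa})$. Outside $E_\Omega$, the non-zero roots of $\fp$ and $\fq$ depend continuously on $\kappa$. Define
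\begin{equation}\label{Sigma}
\Sigma_\kappa=\{-\log X-\kappa\log L\ :\ X,L\in\C^*,\ \fp(\kappa,X)=\fq(\kappa,L)=0\},
\end{equation}
using all branches of the logarithms. This is a finite union of cosets of $2\pi i(\Z+\kappa\Z)$.

Under the correspondence $h^{n+1}\leftrightarrow\zeta^n/n!$, the series $hJ$ becomes $\varphi$. Multiplication by $h$ becomes $I=\int_0^\zeta$, and the substitution $h\mapsto h_j=h/(1+jh)$ at fixed $\kappa$ becomes multiplication by $e^{-j\zeta}$. Since $\kappa/(1+jh)=\kappa-j\kappa h_j$, Taylor's formula turns our two equations into $\mathcal P\varphi=\mathcal Q\varphi=0$, where
\begin{equation}\label{PQ}
\mathcal P=\sum_ju_j(\kappa,I)\,e^{-j\zeta}\sum_{l\ge0}\frac{(-j\kappa)^l}{l!}I^l\partial_\kappa^l,\qquad
\mathcal Q=\sum_jv_j(\kappa,I)\sum_{l\ge0}\frac{j^l}{l!}I^l\partial_\kappa^l .
\end{equation}

Suppose that $\varphi$ has been continued along a path $\Gamma$ from $0$ to $\zeta_0$, for $\kappa$ in a neighbourhood of $\kappa_0$. The series \eqref{PQ} converge along $\Gamma$, because $I^l$ has norm at most $C^l/l!$ and the Taylor coefficients of $u_j,v_j$ in $h$ grow at most geometrically. So the equations persist along $\Gamma$. Let $I_0=\int_{\zeta_0}^\zeta$. Then
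\[
I^lf=I_0^lf+\int_\Gamma\frac{(\zeta-\zeta')^{l-1}}{(l-1)!}f(\zeta')\,d\zeta' .
\]
By the same estimates, the contributions of the last integral to \eqref{PQ} add up to entire functions of $\zeta$. Let $\mathcal P_0,\mathcal Q_0$ be the operators \eqref{PQ} with $I_0$ in place of $I$. We conclude:
\begin{equation}\label{entire}
\mathcal P_0\varphi\text{ and }\mathcal Q_0\varphi\text{ are holomorphic for all }\zeta\in\C\text{ and all }\kappa\text{ near }\kappa_0 .
\end{equation}

\subsection*{Step 2. A rescaling argument}
Write $\varphi=\sum_nb_n(\kappa)w^n$, with $w=\zeta-\zeta_0$. Let $U=\{|\kappa-\kappa_0|\le\delta\}$ be so small that $\varphi$ is holomorphic near $U\times\{\zeta_0\}$ and \eqref{entire} holds near $U$. Let $W$ be holomorphic and nowhere zero near $U$. For $R>0$ put
\[
N_n(R)=\max_{\kappa\in U}|b_n(\kappa)W(\kappa)^n|\,e^{-Rn|\kappa-\kappa_0|},\qquad\gamma(R)=\limsup_{n\to\infty}\frac1n\log N_n(R).
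\]
The function $\gamma$ is non-increasing and bounded above. The next proof rescales around a maximum, as in Zalcman's lemma \cite{Za}.

\begin{lem}[Rescaling]\label{rescale}
Let $\gamma<\gamma(R)$ be a real number such that $\sigma=2(\gamma(R/2)-\gamma)/R<\delta$. Then there are $\kappa_*,w,t\in\C$ with
\[
|\kappa_*-\kappa_0|\le\sigma,\qquad|w|\le e^{-\gamma}|W(\kappa_*)|,\qquad\Big|t+\frac{W'(\kappa_*)}{W(\kappa_*)}\Big|\le2R,
\]
such that
\begin{equation}\label{symbols}
\fp\big(\kappa_*,e^{-\zeta_0-w-\kappa_*wt}\big)=\fq\big(\kappa_*,e^{wt}\big)=0 .
\end{equation}
\end{lem}
\begin{proof}
The sequence $N_n(R)e^{-\gamma n}$ is unbounded. We keep only the infinitely many $n$ for which it is at least $1$ and at least as large as all earlier terms. Let $\kappa_n$ realise the maximum $N_n(R)$. Since
\[
N_n(R/2)\ge N_n(R)\,e^{Rn|\kappa_n-\kappa_0|/2},
\]
we may assume that $\kappa_n\to\kappa_*$ with $|\kappa_*-\kappa_0|\le\sigma$. For $0\le m\le n$ and $\kappa\in U$, the choice of $n$ gives
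\begin{equation}\label{record}
\Big|\frac{b_{n-m}(\kappa)}{b_n(\kappa_n)}\Big|\le e^{-\gamma m}\,|W(\kappa)|^m\,\Big|\frac{W(\kappa_n)}{W(\kappa)}\Big|^n\,e^{Rn|\kappa-\kappa_n|}.
\end{equation}
Put $w_0=e^{-\gamma}|W(\kappa_*)|$ and $t_0=-W'(\kappa_*)/W(\kappa_*)$. Along a subsequence, for each $m$ the functions $b_{n-m}(\kappa_n+v/n)/b_n(\kappa_n)$ converge to an entire function $f_m(v)$, with
\[
|f_m(v)|\le w_0^m\,|e^{t_0v}|\,e^{R|v|}.
\]
Define a linear form on polynomials by $\mathcal L(w^mt^k)=f_m^{(k)}(0)$. Then $\mathcal L(1)=1$, and Cauchy's inequality gives $|\mathcal L(w^m(t-t_0)^k)|\le3w_0^m(2R)^k$. So $\mathcal L$ is a non-zero bounded functional on the Banach algebra of power series converging absolutely on the bidisc $|w|\le w_0$, $|t-t_0|\le2R$.

We show that $\mathcal L$ vanishes on the ideal generated by the two functions in \eqref{symbols}. Fix $m$ and $k$. Take the coefficient of $w^{n-m}$ in $\mathcal P_0\varphi$, apply $n^{-k}\partial_\kappa^k$ at $\kappa_n$, and divide by $b_n(\kappa_n)$. The result tends to $0$, by \eqref{entire} and because $|b_n(\kappa_n)|\ge C^{-n}$.

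We compute the same limit term by term. Put $n'=n-m$. Consider the term of $\mathcal P_0$ with the power $I_0^p$ from $u_j$, the power $w^{e}$ from $e^{-jw}$, and the operator $I_0^l\partial_\kappa^l$. It involves $b^{(l)}_{n'-p-e-l}$, multiplied by
\[
\frac{(n'-p)!}{n'!}\cdot\frac{(n'-p-e-l)!}{(n'-p-e)!}\cdot\frac1{e!\,l!}\ \le\ \frac{C^{p+e+l}}{n^{p+l}\,e!\,l!}.
\]
Here we used $n'!/(n'-r)!\ge(n'/3)^r$ for $r\le n'$. By \eqref{record} and Cauchy's inequality on a circle of radius $r'/(Cn)$, we also have
\[
|b^{(r')}_{n-r}(\kappa_n)|\le C^{r+r'+1}\,n^{r'}\,|b_n(\kappa_n)|\qquad(r\le n,\ r'\le2n).
\]
So, after normalisation, the term is at most $C^{p+e+l+1}n^{-p}/(e!\,l!)$, and dominated convergence applies. The terms with $p>0$ tend to zero, as do those in which one of the $k$ derivatives falls on a coefficient. The others add up to
\[
\sum_{j,e,l}u_j(\kappa_*,0)\,e^{-j\zeta_0}\frac{(-j)^e(-j\kappa_*)^l}{e!\,l!}\,\mathcal L(w^{m+e+l}t^{k+l})
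=\mathcal L\Big(w^mt^k\,\fp\big(\kappa_*,e^{-\zeta_0-w-\kappa_*wt}\big)\Big).
\]
Hence this vanishes. The same argument for $\mathcal Q_0$ gives $\mathcal L\big(w^mt^k\,\fq(\kappa_*,e^{wt})\big)=0$.

The ideal is therefore proper. By Gelfand's theorem, its generators have a common zero in the bidisc.
\end{proof}

\subsection*{Step 3. Proof of Theorem \ref{main}(1)}
Let $\kappa_0\in\Omega\setminus E_\Omega$. Let $\rho$ be the supremum of the radii $\rho'$ such that $\sum b_n(\kappa)w^n$ converges uniformly for $|w|\le\rho'$ and $\kappa$ in some neighbourhood of $\kappa_0$. We claim that
\begin{equation}\label{radius}
\rho\ge\operatorname{dist}(\zeta_0,\Sigma_{\kappa_0}).
\end{equation}
We may assume that $\rho<\infty$. Take $W=1$. The definition of $N_n(R)$ gives $\rho\ge e^{-\gamma(R)}$ for every $R$. So $\gamma(R)$ decreases to a finite limit $\gamma_\infty\ge-\log\rho$ as $R\to\infty$.

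Apply Lemma \ref{rescale} with $\gamma=\gamma_\infty-1/R$, and let $R\to\infty$. Then $R\sigma\to0$. The points obtained satisfy $|w|\le\rho+o(1)$ and $|t|\le2R$. Hence $\kappa_*\to\kappa_0$ and $(\kappa_*-\kappa_0)wt\to0$.

By \eqref{symbols} and the continuity of the roots, $wt$ is within $o(1)$ of a logarithm of a root of $\fq(\kappa_0,\cdot)$. In the same way, $-\zeta_0-w-\kappa_0wt$ is within $o(1)$ of a logarithm of a root of $\fp(\kappa_0,\cdot)$. So the distance from $\zeta_0+w$ to $\Sigma_{\kappa_0}$ tends to zero. This proves \eqref{radius}.

Now let $\kappa_0\notin\R$, so that $\Sigma_{\kappa_0}$ is closed and discrete. A path avoiding it stays at a positive distance from it. By \eqref{radius}, finitely many re-expansions continue $\varphi$ along the whole path, for $\kappa$ near $\kappa_0$. In the variable $\xi$, the set $2\pi i\Sigma_{\kappa_0}$ is a finite union of cosets of $\Lambda_{\kappa_0}$.

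Finally, let $\Omega_n$ be the disc of radius $n$, and put $\Omega_0=\emptyset$. The theorem holds with the discrete set $E=\bigcup_{n\ge1}(E_{\Omega_n}\setminus\Omega_{n-1})$.\qed

\subsection*{Step 4. Proof of Theorem \ref{motion}}
Write $\xi(\kappa)=2\pi iY(\kappa)$. By Step 3 we have $Y(\kappa)\in\Sigma_\kappa$. Away from the branch points of the roots, the sets $\Sigma_\kappa$ form a locally finite union of holomorphic graphs. Two distinct graphs meet over at most countably many values of $\kappa$. By continuity, it is enough to prove the theorem at a point $\kappa_0$ outside all these exceptions. Near $(\kappa_0,Y(\kappa_0))$, the union of the $\Sigma_\kappa$ is then the graph of $Y$.

Take $\zeta_0$ close to $Y(\kappa_0)$ on the given branch, and put $W=Y-\zeta_0$. For $U$ small, \eqref{radius} applies at every point of $U$. By compactness, it gives $\gamma(R)\le0$ for all $R>0$. Since $\varphi(\kappa_0,\cdot)$ is singular at $Y(\kappa_0)$, we also have $\gamma(R)\ge0$.

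Apply Lemma \ref{rescale} with $\gamma=-R^2$, and let $R\to0$. Then $\kappa_*\to\kappa_0$ and $t\to-W'(\kappa_0)/W(\kappa_0)$. By \eqref{symbols} we have $\zeta_0+w\in\Sigma_{\kappa_*}$, and the bound on $|w|$ forces $w=W(\kappa_*)$. Therefore $wt\to-Y'(\kappa_0)$, and
\[
\fq\big(\kappa_0,e^{-Y'(\kappa_0)}\big)=0 .
\]
As $Y'=d\xi/d\log x$, this is the assertion.\qed

\section{Roots of unity, Kashaev series and Ohtsuki series}\label{S6}
In these cases a single equation suffices.

\begin{lem}[One-variable continuation]\label{volterra}
Let $Z\in\C[[h]]$ have a convergent Borel transform, and let $c\ge1$. Suppose that $\sum_ju_j(h)Z(h/(1+jch))=0$, where the $u_j$ are convergent series, not all zero. Then $Z$, as a series in $\hbar$, is $\Sigma$-resurgent for a finite union $\Sigma$ of cosets of $4\pi^2c^{-1}\Z$.
\end{lem}
\begin{proof}
We may assume that the $u_j(0)$ are not all zero. As in Step 1 of Section \ref{S5}, the Borel transform $\psi$ satisfies
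\[
\Big(\sum_ju_j(0)e^{-jc\zeta}\Big)\psi(\zeta)+\int_0^\zeta H(\zeta,\zeta')\psi(\zeta')\,d\zeta'=0
\]
with an entire kernel $H$. Picard iteration for this Volterra equation continues $\psi$ along every path which avoids the zeros of the first factor. These zeros form finitely many cosets of $2\pi ic^{-1}\Z$.
\end{proof}

\subsection{Roots of unity}
\begin{proof}[Proof of Theorem \ref{main}(2)]
Write $\kappa_0=a/c$ in lowest terms, with $c\geq1$. The curve $\kappa=\kappa_0+\mu h$ is the line $\lambda=as/c+\mu$, so it is invariant under $\A^c\B^a$. Consider the relation of Theorem \ref{rec} near $(\kappa_0,0)$, where all the $a_n$ are holomorphic. Divide it by the largest power of $\kappa-\kappa_0-\mu h$ which divides all the $u_j$, and restrict it to the curve. We obtain a non-trivial relation for $Z(h)=J(\kappa_0+\mu h,h)$, of the form required by Lemma \ref{volterra}.

The Borel transform of $Z$ is $\sum_l\mu^lI^l\partial_\kappa^l\varphi/l!$ evaluated at $\kappa_0$, and it converges by Lemma \ref{gevrey}. Since $4\pi^2c^{-1}\Z=\Lambda_{\kappa_0}$, the result follows.
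\end{proof}

As $\Delta(1)=1$, the case $\kappa_0=\mu=0$ gives Theorem \ref{closed} for the Kashaev series.

\subsection{Dehn surgeries}
Let $r>0$ and $p\neq0$. Up to a factor which is a convergent Laurent series in $\hbar$, and up to the convention for the sign of $p$, the Ohtsuki series of the $p/r$ surgery on $K$ is the formal Gaussian integral \cite{Ro2,BL}
\begin{equation}\label{surg}
Z(h)=h^{1/2}\int q^{prm^2}\,(q^{rm}-q^{-rm})(q^m-q^{-m})\,J(2rmh,h)\,dm .
\end{equation}
This means that we substitute $m=vh^{-1/2}$, expand in $h^{1/2}$, and integrate term by term against $e^{2\pi iprv^2}dv$ along a line of steepest descent. By parity, only integral powers of $h$ occur. Multiplication by a convergent series acts on the Borel transform by convolution with an entire function, and division by $\hbar$ acts by differentiation. So it suffices to treat $Z$.

\begin{proof}[End of the proof of Theorem \ref{closed}]
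By Lemma \ref{gevrey}, the coefficient of $\kappa^jh^n$ in $J$ is at most $C^{n+j+1}n!$. The Gaussian moment of $\kappa^j$ is $h^{j/2}$ times a number bounded by $C^{j+1}\lfloor j/2\rfloor!$. So the Borel transform of $Z$ converges. By Lemma \ref{volterra}, it remains to find a recursion in the level.

We repeat Sections \ref{S2} and \ref{S3} with $\lambda=2rm$, treating $m$ as a further summation variable $k_{d+1}$. The ring $\cO$ now consists of germs in $(h,\eta)$. The term $q^{prm^2}F$ again has the form \eqref{term}, in $d+1$ variables:
\begin{itemize}
\item The factors $q^{prm^2}$ and $x^{l(k)}$ become part of $q^Q$. The Hessian stays integral, and its new diagonal entry is even.
\item The symbols $(x^{-1}q;q)_{\ell}$ become $(q;q)_{\ell-2rm}$. They occur only in quotients of two such symbols, which are finite products.
\item The two remaining factors in \eqref{surg} are Laurent polynomials in $z_{d+1}=q^m$.
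\end{itemize}

Only the summation has to be redefined. After removing the Gaussian factor, the value of a descendant at $k\in\Z^d$ lies in $\C(\varepsilon)[v^{\pm1}]((h^{1/2}))$. Indeed, each $1-x^{-1}q^j$ is $h^{1/2}v$ times a unit. The order in $h$ of this value is $|k|/2-O(M)$. So we can sum over $k$ and then integrate term by term in $v$, along the line of steepest descent indented at $v=0$. Taylor series in $y_{d+1}=hm/b=h^{1/2}v/b$ also converge in this ring.

Exact forms have integral zero. Hence the integral is invariant under the formal changes of variable $v\mapsto v+h^{1/2}$ and $v\mapsto v/b$. The first says that it is invariant under $m\mapsto m+1$. The second says that it commutes with $\A$, applied at fixed $m$, up to the factor $b\in\cO$.

These are the only properties of summation used in Propositions \ref{finite} and \ref{level}. So the regularised integral lies in a finite-dimensional $\K$-space which is stable under $\A$. Its coefficients are polynomials in $\varepsilon$. Removing the regulator as in Section \ref{S4} gives the required recursion for $Z$.
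\end{proof}

\section{Example: the trefoil knot}\label{S7}
For the closure of $\sigma^3\in B_2$, only one jump can be non-zero, and \eqref{F0} gives
\[
J=\frac qx\sum_{k\ge0}x^{-k}(x^{-1}q;q)_k .
\]
Here the loop expansion is known in closed form (see \cite{GM}). With $u=\log x$,
\[
(x^{1/2}-x^{-1/2})\,J=q^{23/24}\exp\Big(\frac\hbar6\,\partial_u^2\Big)\frac{x^{1/2}-x^{-1/2}}{x-1+x^{-1}} .
\]
The last fraction has simple poles at $u_j^\pm=2\pi i(j\pm\frac16)$, for $j\in\Z$. Each pole contributes to the Borel transform a square root singularity at
\[
\xi=\tfrac32(u-u_j^\pm)^2=-6\pi^2\big(\kappa\mp\tfrac16\big)^2+4\pi^2\Big(3j\kappa-\frac{3j^2\pm j}2\Big).
\]
These points lie in two cosets of $\Lambda_\kappa$, as in Theorem \ref{main}. They satisfy
\[
\exp(-d\xi/du)=e^{-3(u-u_j^\pm)}=-x^{-3}.
\]
This is the non-abelian component $1+Lx^3=0$ of the $A$-polynomial, as in Theorem \ref{motion}. For $\kappa=0$ we recover the singularities $-\pi^2n^2/6$, with $n$ prime to $6$, of the Kontsevich--Zagier series \cite{CG}. They lie in the single coset $-\pi^2/6+4\pi^2\Z$.

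\begin{thebibliography}{99}\small
\bibitem{AK} J. E. Andersen, R. Kashaev, \emph{A TQFT from quantum Teichm\"uller theory}, Comm. Math. Phys. 330 (2014).
\bibitem{AM} J. E. Andersen, W. E. Misteg\aa rd, \emph{Resurgence analysis of quantum invariants of Seifert fibered homology spheres}, J. London Math. Soc. 105 (2022).
\bibitem{An} C. Anghel, \emph{$U_q(sl(2))$-quantum invariants from an intersection of two Lagrangians in a symmetric power of a surface}, arXiv:2111.01125.
\bibitem{BG} D. Bar-Natan, S. Garoufalidis, \emph{On the Melvin--Morton--Rozansky conjecture}, Invent. Math. 125 (1996).
\bibitem{BL} D. Bar-Natan, R. Lawrence, \emph{A rational surgery formula for the LMO invariant}, Israel J. Math. 140 (2004).
\bibitem{CG} O. Costin, S. Garoufalidis, \emph{Resurgence of the Kontsevich--Zagier series}, Ann. Inst. Fourier 61 (2011).
\bibitem{E} J. \'Ecalle, \emph{Les fonctions r\'esurgentes I--III}, Publ. Math. d'Orsay (1981--1985).
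\bibitem{Fa} L. D. Faddeev, \emph{Discrete Heisenberg--Weyl group and modular group}, Lett. Math. Phys. 34 (1995).
\bibitem{FW} V. Fantini, C. Wheeler, \emph{Summability for state integrals of hyperbolic knots}, preprint (2024).
\bibitem{G} S. Garoufalidis, \emph{Chern--Simons theory, analytic continuation and arithmetic}, Acta Math. Vietnam. 33 (2008).
\bibitem{GGM} S. Garoufalidis, J. Gu, M. Mari\~no, \emph{Peacock patterns and resurgence in complex Chern--Simons theory}, Res. Math. Sci. 10 (2023).
\bibitem{GGMW} S. Garoufalidis, J. Gu, M. Mari\~no, C. Wheeler, \emph{Resurgence of Chern--Simons theory at the trivial flat connection}, arXiv:2111.04763.
\bibitem{GL1} S. Garoufalidis, T. T. Q. L\^e, \emph{The colored Jones function is $q$-holonomic}, Geom. Topol. 9 (2005).
\bibitem{GL2} S. Garoufalidis, T. T. Q. L\^e, \emph{Gevrey series in quantum topology}, J. Reine Angew. Math. 618 (2008).
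\bibitem{GW} S. Garoufalidis, C. Wheeler, \emph{Modular $q$-holonomic modules}, arXiv:2203.17029.
\bibitem{GZ} S. Garoufalidis, D. Zagier, \emph{Knots, perturbative series and quantum modularity}, SIGMA 20 (2024).
\bibitem{GM} S. Gukov, C. Manolescu, \emph{A two-variable series for knot complements}, Quantum Topol. 12 (2021).
\bibitem{HL} V. Huynh, T. T. Q. L\^e, \emph{On the colored Jones polynomial and the Kashaev invariant}, J. Math. Sci. 146 (2007).
\bibitem{LLS} J. Li, Y. Li, H.-Y. Sun, \emph{Whitehead doubles and the failure of the AJ conjecture}, arXiv:2611.24826.
\bibitem{MM} P. Melvin, H. Morton, \emph{The coloured Jones function}, Comm. Math. Phys. 169 (1995).
\bibitem{P1} S. Park, \emph{Large color $R$-matrix for knot complements and strange identities}, J. Knot Theory Ramifications 29 (2020).
\bibitem{P2} S. Park, \emph{Inverted state sums, inverted Habiro series, and indefinite theta functions}, preprint (2021).
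\bibitem{P3} S. Park, \emph{Flow loops and quantum groups}, arXiv:2605.21382.
\bibitem{Ro2} L. Rozansky, \emph{The trivial connection contribution to Witten's invariant and finite type invariants of rational homology spheres}, Comm. Math. Phys. 183 (1997).
\bibitem{Ro} L. Rozansky, \emph{The universal $R$-matrix, Burau representation, and the Melvin--Morton expansion of the colored Jones polynomial}, Adv. Math. 134 (1998).
\bibitem{Sa} C. Sabbah, \emph{Syst\`emes holonomes d'\'equations aux $q$-diff\'erences}, in: $D$-modules and microlocal geometry, de Gruyter (1993).
\bibitem{Za} L. Zalcman, \emph{A heuristic principle in complex function theory}, Amer. Math. Monthly 82 (1975).
\end{thebibliography}
\end{document}
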